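# Optimal lightness of spanners in snowflake, doubling and Euclidean spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gottlieb and Solomon proved that snowflakes of doubling metrics, and finite-dimensional $\ell_p$ spaces, have light $(1+\varepsilon)$-spanners. We prove three bounds with optimal dependence on $\varepsilon$. In doubling dimension $d>1$, the greedy spanner has lightness $O(\varepsilon^{-(d+1)})$. In every normed space of dimension $d\ge2$, lightness $O(\varepsilon^{-d})$ is achievable. In Euclidean dimension $d\ge3$, Steiner points give lightness $O(\varepsilon^{-d/2})$. The first two bounds remove the remaining logarithmic factors from the best previous results. The third improves the previous $\tilde O(\varepsilon^{-(d+1)/2})$ by a polynomial factor.

## 1. Results

Let $(X,\rho)$ be a finite metric space whose minimum spanning tree (MST) has weight $W>0$, and let $0<\varepsilon\le1/2$. A *$(1+\varepsilon)$-spanner* is a graph on $X$, weighted by $\rho$, that preserves all distances within a factor $1+\varepsilon$. Its *lightness* is its weight divided by $W$. A Euclidean *Steiner* spanner may use extra vertices, and need only preserve distances between points of $X$. The *greedy* spanner [1] examines pairs in order of distance, and adds an edge when the pair's current stretch exceeds $1+\varepsilon$.

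### Previous results

Gottlieb and Solomon [7] proved lightness $\varepsilon^{-O(d/\alpha)}/(1-\alpha)$ for the snowflake $(X,\rho^\alpha)$ of a metric of doubling dimension $d$. With a sharp packing estimate, their argument gives $O(\varepsilon^{-(d/\alpha+1)}/(1-\alpha))$. They also proved lightness $\varepsilon^{-\tilde O(d)}$ in $\ell_p^d$. Gottlieb [6] and Borradaile, Le and Wulff-Nilsen [3] removed the need for snowflaking.

The best previous bounds are listed below, where $\tilde O$ hides powers of $\log(1/\varepsilon)$.

| Setting | Upper bound | Lower bound | This paper |
|---|---|---|---|
| Doubling dimension $d>1$ | $\tilde O(\varepsilon^{-(d+1)})$, Le–Solomon [11] | $\Omega(\varepsilon^{-(d+1)})$ for integer $d$, La et al. [9] | $O(\varepsilon^{-(d+1)})$ |
| Euclidean, $d\ge2$ | $O(\varepsilon^{-d}\log\frac1\varepsilon)$, Le–Solomon [10] | $\Omega(\varepsilon^{-d})$ [10] | $O(\varepsilon^{-d})$, for every norm |
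| Euclidean Steiner, $d\ge3$ | $\tilde O(\varepsilon^{-(d+1)/2})$ [11] | $\Omega(\varepsilon^{-d/2})$, Bhore–Tóth [2] | $O(\varepsilon^{-d/2})$ |

The planar Steiner case was settled in [2]. The gap for $d\ge3$ was still recorded as open in May 2026 [5].

### New results

A set is *$s$-separated* if its pairwise distances are at least $s$. A space has *packing bound $(\lambda,d)$* if, for $0<s\le R$, every $s$-separated set of diameter at most $R$ has at most $\lambda(R/s)^d$ points. Doubling dimension at most $d$ implies packing bound $(4^d,d)$, by repeated halving.

For $d\ge1$, put $k^*=\lfloor\log_2(1/\varepsilon)\rfloor$ and
$$\Lambda_d(\varepsilon)=\varepsilon^{-(d+1)}\sum_{k=0}^{k^*}2^{-k(d-1)}=\Theta\Big(\varepsilon^{-(d+1)}\min\Big\{\log\frac1\varepsilon,\frac d{d-1}\Big\}\Big).$$

**Theorem 1.** In a space with packing bound $(\lambda,d)$, the greedy $(1+\varepsilon)$-spanner has lightness $O(\Lambda_d(\varepsilon))$. Conversely, there is a space with packing bound $(3\cdot2^d,d)$ in which every $(1+\varepsilon)$-spanner has lightness $\Omega(\Lambda_d(\varepsilon))$. The constants depend only on upper bounds for $\lambda$ and $d$.

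**Corollary 2.** Let $\rho$ have doubling dimension at most $d$, where $d\ge1$, and let $0<\alpha<1$. The greedy $(1+\varepsilon)$-spanner of $(X,\rho^\alpha)$ has lightness
$$O\Big(\varepsilon^{-(d/\alpha+1)}\min\Big\{\log\frac1\varepsilon,\frac d{d-\alpha}\Big\}\Big),$$
with a constant depending only on an upper bound for $d/\alpha$. This is optimal for each fixed $\alpha$ and integer $d$.

Thus for $d>1$, neither the factor $1/(1-\alpha)$ of [7] nor the logarithms of [11] are needed.

**Theorem 3.** Every finite subset of a normed space of dimension $d\ge2$ has a $(1+\varepsilon)$-spanner with lightness $O_d(\varepsilon^{-d})$ and maximum degree $O_d(\varepsilon^{-(d-1)})$.

**Theorem 4.** Every finite subset of Euclidean $\mathbb R^d$, $d\ge3$, has a Steiner $(1+\varepsilon)$-spanner with lightness $O_d(\varepsilon^{-d/2})$.

We make no claim about hop-diameter or running time.

**Sources of ideas.** Charging edges to a decreasing sum of cluster diameters comes from [4, 3, 11]. We define this potential as a minimum, which lets us spend it at several resolutions and in several metrics. Directional decompositions and Steiner shallow-light trees are used in [13, 2]. Lemma 7 applies a coarse form of the Jones–Okikiolu travelling salesman estimate [8, 12] after contracting one direction. All the spanner estimates we use are proved below.

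**Conventions.** We write $A\lesssim B$ for $A=O(B)$. Balls are closed. An *$s$-net* is a maximal $s$-separated subset. A *scale* is a power of two.

## 2. A potential and its local budgets

Let $(V,D)$ be a finite metric space, with zero distances allowed. Suppose it has a spanning tree of length at most $W$ whose edges have length at most $\eta$. In our applications this is a subdivided MST, and $\eta$ is smaller than each of the finitely many resolutions we use.

For $r\ge\eta$, let $D_r(x,y)$ be the least length of a chain in $V$ from $x$ to $y$ whose steps have length at most $r$. Clearly $D\le D_r$.

An *$r$-skeleton* is a finite family of nonempty subsets of $V$, called *clusters*, such that:

- every cluster has diameter at most $r$;
- the intersection graph of the clusters is connected;
- every point of $V$ is within distance $r$ of a cluster.

The *mass* of a family $\mathcal A$ is $\nu(\mathcal A)=\sum_{U\in\mathcal A}\operatorname{diam}U$. Its *saving* is $\nu(\mathcal A)-\operatorname{diam}\bigcup\mathcal A$, taken to be zero for the empty family. *Merging* a subfamily means replacing it by its union. This preserves the last two skeleton properties and reduces the mass by the saving.

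Let $\Phi(r)$ be the least mass of an $r$-skeleton. The function $\Phi$ is nonincreasing, and the tree edges show that $\Phi\le W$. Hence, for $b>a$ and any finite set of scales $L$ with $aL\ge\eta$,
$$\sum_L\big(\Phi(aL)-\Phi(bL)\big)\le\lceil\log_2(b/a)\rceil\,W.\tag{1}$$

Given $r$, fix a minimum $r$-skeleton and a rooted spanning tree $\Gamma$ of its intersection graph. For each $x\in V$, fix a cluster $[x]$ within distance $r$ of $x$. We use three facts.

**(F1)** If $\mathcal A$ is connected in $\Gamma$, any two points of $\bigcup\mathcal A$ have $D_r$-distance at most $\nu(\mathcal A)$.

**(F2)** A path in $\Gamma$ of mass at least $t>0$ has an initial segment of mass in $[t,t+r]$. If the path starts at $[x]$, this segment lies in $B(x,t+2r)$.

**(F3)** Suppose $S$ is $s$-separated, $|S|\ge2$ and $s\ge10r$. Then there are disjoint families of clusters $\mathcal I_x$, for $x\in S$, such that $\mathcal I_x$ has mass at least $s/4$ and lies in $B(x,0.45s)$.

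The first two facts are immediate. For (F3), take $y\in S\setminus\{x\}$. The path from $[x]$ to $[y]$ has mass at least $s-2r$, so (F2) applies with $t=s/4$.

**Lemma 5 (budgets).** Let $\eta\le r\le R/10$. Suppose $N\subseteq V$ can be coloured with $\chi$ colours so that points of the same colour are more than $20R$ apart. There are numbers $\sigma(p)\ge0$ with
$$\sum_{p\in N}\sigma(p)\le\chi\big(2\Phi(r)-2\Phi(20R)+R\big)$$
such that the following hold for each $p\in N$, with $B=B(p,R)$ and $\sigma=\sigma(p)$.

**(a)** For $10r\le s\le R$, every $s$-separated subset of $B$ has at most $(16R+4\sigma)/s$ points.

**(b)** If $\sigma<R$, there are functions $\pi:B\to[0,15R]$ and $h:B\to[0,\sigma]$ such that, for all $x,y\in B$,
$$D_r(x,y)\le|\pi(x)-\pi(y)|+h(x)+h(y)+3r,\tag{2}$$
$$|\pi(x)-\pi(y)|\le D(x,y)+4\sigma+5r.\tag{3}$$
Moreover, every $10r$-separated subset of $\{x\in B:h(x)\ge r\}$ has at most $\sigma/r$ points.

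**(c)** If $\sigma<R$, then $D_r-D\le6\sigma+8r$ on $B$. Also, any three points of $B$ can be named $x,y,z$ so that $D(x,y)+D(y,z)-D(x,z)\le8\sigma+11r$.

*Proof.* Call a non-root cluster *low* if every downward path starting with it has mass less than $7R$. Descendants of low clusters are low. By (F1), deleting all low clusters leaves an $8R$-skeleton. Their total mass is therefore at most $\Phi(r)-\Phi(20R)$.

Let $\mathcal U_p$ be the family of clusters contained in $B(p,10R)$. Define $\sigma(p)$ as the sum of three terms:

1. the largest saving of a subfamily of $\mathcal U_p$;
2. the mass of the low clusters in $\mathcal U_p$;
3. $R$ if the root belongs to $\mathcal U_p$, and zero otherwise.

Within one colour, the families $\mathcal U_p$ are disjoint. Merging all their best subfamilies gives a $20R$-skeleton, so the first terms sum to at most $\Phi(r)-\Phi(20R)$. The second terms satisfy the same bound, and the third terms sum to at most $R$. This proves the bound on $\sum\sigma(p)$.

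(a) Let $S$ be such a set; we may assume $|S|\ge2$. The families from (F3) lie in $B(p,2R)$. Together they have saving at least $|S|s/4-4R$, which must be at most $\sigma$.

(b) Since $\sigma<R$, the root is not in $\mathcal U_p$. Walk upward from $[p]$ to the first cluster $U^*$ that is not low. The low clusters on this walk have mass less than $R$, since otherwise (F2) would make the second term of $\sigma$ at least $R$. Thus $U^*\subseteq B(p,R+2r)$, and $U^*$ is not the root.

There is a downward path from $U^*$ of mass at least $7R$. The path from $U^*$ to the root also has mass at least $7R$, because it leaves $B(p,10R)$. Truncate both paths to have mass in $[7R,7R+r]$. Their union is a path $\mathcal P$ lying in $B(p,9R)$, and its mass $m$ satisfies $13R\le m\le15R$.

Let $\mathcal Z$ consist of the clusters outside $\mathcal P$ that are contained in $B(p,3R)$. Two points of $\bigcup\mathcal P$ are at distance at most $m$. Every other pair in $\bigcup(\mathcal P\cup\mathcal Z)$ is at distance at most $12R\le m$. Since the savings of $\mathcal P\cup\mathcal Z$ and $\mathcal P$ are at most $\sigma$,
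$$\nu(\mathcal Z)\le\sigma,\qquad\operatorname{diam}\bigcup\mathcal P\ge m-\sigma.\tag{4}$$

Orient $\mathcal P$, and define the *position* of one of its clusters as the total mass preceding it. For $x\in B$, follow $\Gamma$ from $[x]$ until it first meets $\mathcal P$. Let $\pi(x)$ be the position of the cluster reached. Let $\mathcal Q_x$ be the part of the walk before that cluster, and put $h(x)=\nu(\mathcal Q_x)$.

If $h(x)\ge R$, then (F2) gives mass at least $R$ in $\mathcal Z$, contradicting (4). So $h(x)<R$. It follows that $\mathcal Q_x\subseteq\mathcal Z$ and $h(x)\le\sigma$. If $h(x)\ge r$, then (F2) gives clusters of $\mathcal Z$ of mass at least $r$ inside $B(x,3r)$. This proves the counting statement. Inequality (2) follows from (F1).

For (3), assume $\pi(x)\le\pi(y)$. Let $a,b$ realize the diameter of $\bigcup\mathcal P$, lying in clusters at positions $s\le t$. By (4) and (F1), going from $a$ to $b$ directly or through $x$ and $y$ gives
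$$m-\sigma\le t-s+r,$$
$$m-\sigma\le|s-\pi(x)|+D(x,y)+|t-\pi(y)|+2\sigma+4r.$$
Add these inequalities, and use $|s-\pi(x)|-s\le\pi(x)$ and $|t-\pi(y)|+t\le2m-\pi(y)$. The result is (3).

(c) Combine (2) and (3). For three points, order them by $\pi$. ∎

We always apply Lemma 5 once per scale $L\le W$, with $r=aL$ and $R=bL$, where $a,b$ do not depend on $L$ and $b=O(1)$. The set $N$ will be $\Omega(R)$-separated in a space with a packing bound, so greedy colouring gives $\chi=O(1)$. Then (1) yields
$$\sum_L\sum_p\sigma(p)\lesssim W\log(b/a).\tag{5}$$

## 3. Doubling and snowflake metrics

### 3.1 The upper bound in Theorem 1

Let $H$ be the greedy spanner. It contains the MST $T$ that Kruskal's algorithm finds using the same order. Every edge $e=xy$ of $H$ satisfies the standard inequality
$$\operatorname{dist}_{H-e}(x,y)>(1+\varepsilon)\rho(e).\tag{6}$$
Otherwise $e$ would lie on a cycle of length at most $(2+\varepsilon)\rho(e)$, and the last edge of that cycle to be examined would have been rejected.

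Subdivide the edges of $T$ finely. Let $V$ be the resulting vertex set, and $D$ the shortest-path metric of the subdivided $H$. On $X$ we have $\rho\le D\le2\rho$, so $(X,D)$ has packing bound $(2^d\lambda,d)$. Balls and nets in this subsection refer to $D$.

For a scale $L$, let $F_L$ be the set of non-tree edges with length in $[L,2L)$. Consider only scales where $F_L$ is nonempty. Put
$$r=\varepsilon L/1000,\qquad R=3L,$$
and apply Lemma 5 to an $L$-net $N_L$ of $X$. Partition $F_L$ into sets $F_p$, for $p\in N_L$, so that all endpoints of $F_p$ lie in $B(p,R)$.

Let $D'$ be distance in the subdivided $H-F_L$. A path shorter than $L$ uses no edge of $F_L$. Hence $D'\le D_r$, and $D'=D$ on pairs at $D$-distance less than $L$. For distinct edges $e=xy$ and $e'=x'y'$ of $F_L$, inequality (6) gives
$$D'(x,y)>\rho(e)+1000r,\tag{7}$$
$$D'(x,x')+\rho(e')+D'(y',y)>\rho(e)+1000r.\tag{8}$$
Taking $e$ to be the longer edge in (8) shows that
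$$D(x,x')\text{ and }D(y,y')\text{ cannot both be at most }20r.\tag{9}$$

Let $S_p$ be a $10r$-net of $X\cap B(p,R)$, and put $n_p=|S_p|$. By (9), $|F_p|\le n_p^2$.

By packing, there is a constant $C\ge1$ such that, for $0\le k\le k^*$, the set $S_p$ splits into at most $C(2^k\varepsilon)^{-d}$ groups of diameter at most $2^kr$. Define
$$m_k=10C\varepsilon^{-d}2^{-k(d-1)}.$$
Then $n_p\le m_0$ and $1<m_{k^*}\lesssim1/\varepsilon$. Call $p$ *crowded* if $n_p>m_{k^*}$.

**Uncrowded points.** We claim that these satisfy
$$L|F_p|\lesssim\varepsilon^{-2}\sigma(p).\tag{10}$$
If $\sigma=\sigma(p)\ge R$, this follows from $|F_p|\le n_p^2$. Otherwise use Lemma 5(b).

The endpoints with $h\ge r$ have a $10r$-net of size at most $\sigma/r$. By (9), at most $n_p\sigma/r$ edges have such an endpoint. This is within the bound (10).

Orient each remaining edge $e=xy$ so that $\pi(x)\le\pi(y)$, and put
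$$g(e)=\pi(y)-\pi(x)-\rho(e).$$
By (2), (3) and (7), we have $995r<g(e)\le4\sigma+5r$. So if any such edge exists, then $\sigma\ge r$ and all values of $g$ lie in $[0,9\sigma]$.

Suppose two of these edges satisfy $|\pi(x)-\pi(x')|\le r$ and $|g(e)-g(e')|\le r$. Name them so that $\pi(y')\le\pi(y)$. By (2), the left side of (8) is at most
$$6r+\big(\pi(y')-\pi(x')-g(e')\big)+\big(\pi(y)-\pi(y')+5r\big)\le\rho(e)+13r,$$
a contradiction. The points $(\pi(x),g(e))$ are therefore $r$-separated in a $15R\times9\sigma$ rectangle. There are $O(R\sigma/r^2)$ of them, which proves (10).

By (5), uncrowded points contribute total weight $O(\varepsilon^{-2}\log(1/\varepsilon)W)$. This is $O(\Lambda_d(\varepsilon)W)$, because each of the $k^*+1$ terms of $\Lambda_d(\varepsilon)$ is at least $\varepsilon^{-2}$.

**Crowded points.** Here we show that the potential drops within few scales when $n_p$ is large.

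Suppose $n_p>m_k$. Apply (F3) to $S_p$ with $s=10r$, obtaining families of total mass at least $2.5n_pr$. For each group of diameter at most $2^kr$, merge the families belonging to its points. Each new cluster has diameter at most $10\cdot2^kr$, and the new clusters have total mass at most $m_kr$. The mass thus drops by at least $n_pr$.

We can do this simultaneously for all such $p$ of one colour. Hence
$$\sum_{p\in N_L:\,n_p>m_k}n_pr\lesssim\Phi(r)-\Phi(2^{k+4}r).$$
Summing over scales with (1) gives
$$\sum_L\ \sum_{p:\,n_p>m_k}n_pL\lesssim(k+4)W/\varepsilon.\tag{11}$$

Every crowded $p$ satisfies
$$n_p\le m_{k^*}+\sum_{k=1}^{k^*}(m_{k-1}-m_k)\mathbf 1[n_p>m_k].$$
Multiply by $n_pL$, sum over crowded points and scales, and use (11). Their contribution to the weight is at most
$$\sum2Ln_p^2\lesssim\frac W\varepsilon\Big[(k^*+4)m_{k^*}+\sum_{k=1}^{k^*}(k+4)(m_{k-1}-m_k)\Big].$$
The bracket equals $5m_0+m_1+\dots+m_{k^*-1}$. The total is therefore $O(\Lambda_d(\varepsilon)W)$. ∎

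### 3.2 The lower bound in Theorem 1

We may assume that $\varepsilon$ is small. Put $n=\lfloor1/(4\varepsilon)\rfloor$ and $M=\lfloor n^d\rfloor$. The points are the pairs $(i,a)$ with $i\in\{1,\dots,M\}$ and $a\in\{1/n,2/n,\dots,1\}$. Those with a given $i$ form a *column*. Define
$$\rho((i,a),(j,b))=\begin{cases}|a-b|,&i=j,\\1+|i-j|^{1/d},&i\ne j.\end{cases}$$
This is a metric, and $W\le3M$.

Consider an $s$-separated set of diameter at most $R$, where $s\le R$.

- If $R<2$, it lies in one column and has at most $2R/s$ points.
- If $s\le2\le R$, it meets at most $2R^d$ columns, in at most $3/s$ points each.
- If $s>2$, its column indices differ by at least $(s/2)^d$, so it has at most $(2R/s)^d+1$ points.

This gives packing bound $(3\cdot2^d,d)$.

Two columns at distance $\ell$ satisfy $\ell\ge2$ and $\varepsilon\ell<1$. A path between them with two or more inter-column edges has length at least $\ell+1$. So a spanner path uses exactly one such edge, and travels at most $\varepsilon\ell$ inside the columns. One edge thus serves at most $(2\varepsilon\ell n+1)^2\le\ell^2$ pairs, and the edges between the two columns weigh at least $n^2/\ell$.

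For each $q\le M/2$, at least $M/2$ pairs of columns have index difference $q$. Up to a constant factor, the lightness is at least
$$n^2\sum_{q\le M/2}q^{-1/d}\gtrsim\varepsilon^{-2}\sum_{k=0}^{k^*}2^{k(d-1)}\gtrsim\Lambda_d(\varepsilon).$$
For the first inequality, group the values $q\in[2^{kd},2^{(k+1)d})$. Only the last $O(1)$ groups can be incomplete or missing. ∎

### 3.3 Proof of Corollary 2

The snowflake has packing bound $(4^d,d/\alpha)$, so Theorem 1 gives the upper bound.

For optimality we snowflake the example of [9]. Take all words of length $k$ over $2^d$ letters. Two words are at distance $2^j$ if $j$ is the last position where they differ. This ultrametric has doubling dimension $d$. Choose the largest $k$ with $2^{\alpha k}<1/\varepsilon$.

In the snowflake, every detour adds at least $1$, so the only $(1+\varepsilon)$-spanner is the complete graph. Its weight is $\Omega(2^{2dk+\alpha k})$. On the other hand,
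$$W\le\sum_{j=1}^k2^{d(k-j+1)+\alpha j}=O_{d,\alpha}(2^{dk}).$$
The lightness is therefore $\Omega_{d,\alpha}(\varepsilon^{-(d/\alpha+1)})$. ∎

## 4. Normed spaces and Steiner spanners

We prove Theorems 3 and 4 together. Constants now depend only on $d$. Write $\|\cdot\|$ for the given norm and $|\cdot|$ for the Euclidean norm. By John's theorem we may assume $|z|\le\|z\|\le\sqrt d\,|z|$. In Theorem 4 the norms coincide.

For a sufficiently small constant $c=c(d)\le10^{-3}$, put
$$\delta=c\varepsilon\ \text{ in Theorem 3},\qquad\delta=c\sqrt\varepsilon\ \text{ in Theorem 4}.$$
In both cases the goal is weight $O(\delta^{-d}W)$.

Let $\mathcal D$ be a $\delta$-net of the Euclidean unit sphere. It has $O(\delta^{-(d-1)})$ points, and a cap of radius $t\ge\delta$ contains $O((t/\delta)^{d-1})$ of them. Given $u\in\mathcal D$, call $\langle z,u\rangle$ the *height* of $z$, and write $z^\perp=z-\langle z,u\rangle u$. Define the cylinder
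$$C_u(x;w,\ell)=\{z:|(z-x)^\perp|\le w,\ |\langle z-x,u\rangle|\le\ell\}.$$

Let $J$ be the least integer with $5^{-J}\le\delta^2$. At scale $L$, for each *level* $0\le j\le J$, put
$$w_j=4^{-j}\delta L,\qquad\ell_j=5^{-j}L.$$
Theorem 3 uses only level $0$. Since $5/4\le5^{1/7}$,
$$\frac{w_j}{\ell_j}=\delta(5/4)^j,\qquad(5/4)^J\le2\delta^{-2/7},\qquad\frac{\delta^3L}5\le\delta\ell_j\le w_j\le\ell_j.\tag{12}$$

Call a multiset *$(u,j)$-sparse* if every cylinder $C_u(z;w_j,\ell_j)$ contains $O(1)$ of its points. The same then holds for cylinders enlarged by a constant factor.

### 4.1 The construction

Orient each pair $(x,y)$ of points of $X$ arbitrarily. Give it a *type* $(u,L)$, where $L$ is the scale with $L\le|y-x|<2L$ and $u\in\mathcal D$ is within $\delta$ of $(y-x)/|y-x|$. Thus
$$|(y-x)^\perp|\le\delta|y-x|,\qquad\langle y-x,u\rangle\ge(1-\delta)|y-x|.\tag{13}$$

Start with an MST $T$ for the given norm, and examine the pairs in order of Euclidean length. If a pair $(x,y)$ of type $(u,L)$ has current stretch greater than $1+\varepsilon$, *buy the tube* $\tau=(x,u,L)$. We call $x$ its *centre* and $(x,y)$ its *witness*. Buying the tube adds a graph, its *gadget*, built for the set
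$$X_\tau=X\cap C_u(x;3\delta L,3L).$$
The gadget will have two properties.

**(G1)** Every edge has length at least $\delta^2L/100$.

**(G2)** Once it is added, every pair $(a,b)$ of type $(u,L)$ in $X_\tau$ has graph distance at most $(1+\varepsilon)\|a-b\|-\varepsilon L/8$.

By (G2), the final graph $H$ is a $(1+\varepsilon)$-spanner. By (13) and (G2), no later tube of type $(u,L)$ has its centre in $C_u(x;\delta L,L)$. In particular, the centres of the tubes of type $(u,L)$ are $(u,0)$-sparse.

When checking (G2), we may assume inductively that all pairs at Euclidean distance less than $L$ already have stretch at most $1+\varepsilon$.

**The gadget for Theorem 3.** Divide the cylinder into 24 slabs of height $L/4$. In each occupied slab, mark a highest and a lowest point of $X_\tau$. Join any two marked points whose heights differ by at least $L/4$. This costs $O(L)$ and satisfies (G1).

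For (G2), let $a'$ be the highest marked point in the slab of $a$, and $b'$ the lowest in the slab of $b$. The heights of $a,a',b',b$ are nondecreasing, and $a'b'$ is a gadget edge. Differences of points in $X_\tau$ have perpendicular part at most $6\delta L$. Hence
$$\|a-a'\|+\|a'-b'\|+\|b'-b\|\le\|a-b\|+24\sqrt d\,\delta L.$$
The first and last pairs already have stretch at most $1+\varepsilon$. The middle pair has stretch $1$ and length at least $L/4$. The graph distance from $a$ to $b$ is thus at most
$$(1+\varepsilon)\|a-b\|+48\sqrt d\,\delta L-\varepsilon L/4,$$
which gives (G2) for small $c$.

**The gadget for Theorem 4.** Use orthonormal coordinates with last axis $u$. Let $q_j(a)$ be a point nearest to $a$ in the lattice
$$w_j\mathbb Z^{d-1}\times(\ell_j/100)\mathbb Z,$$
and put $q_j^\pm(a)=q_j(a)\pm(\ell_j/10)u$. Let $X_j(\tau)\subseteq X_\tau$ contain one point for each value that $q_j$ takes on $X_\tau$. This set is $(u,j)$-sparse.

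For each $a\in X_J(\tau)$ and each sign, add the path
$$a,\ q_J^\pm(a),\ q_{J-1}^\pm(a),\ \dots,\ q_0^\pm(a).$$
Also join $q_0^+(a)$ to $q_0^-(b)$, for $a,b\in X_J(\tau)$, whenever the second is at least $L/4$ higher than the first. Shared edges are added only once within the gadget.

The edge entering $q_j^+(a)$ rises by between $\ell_j/20$ and $\ell_j$, and has perpendicular part $O(w_j)$. So its length is $O(\ell_j)$ and exceeds its rise by
$$O(w_j^2/\ell_j)=O\big((5/16)^j\delta^2L\big).$$
The descending paths are symmetric. This gives (G1).

For each value of $q_j$ there are $O(1)$ possible values of $q_{j+1}$, and $|X_0(\tau)|=O(1)$. The gadget therefore has weight
$$O\Big(\sum_{j=0}^J\ell_j|X_j(\tau)|\Big).\tag{14}$$

For (G2), move from $a$ and $b$ to their representatives $a',b'\in X_J(\tau)$ along existing paths of length $O(\delta^2L)$. Between the representatives, use the ascending path of $a'$, the edge $q_0^+(a')q_0^-(b')$, and the reversed descending path of $b'$. The middle edge exists by (13). Its perpendicular part is $O(\delta L)$, so its length exceeds its rise by $O(\delta^2L)$. The rises add up to $\langle b'-a',u\rangle$. The whole route has length at most $|a-b|+O(\delta^2L)$, which gives (G2) for small $c$.

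### 4.2 Budgets in the graph metric

Subdivide $T$ finely along its straight edges, and let $V$ be its vertex set. Let $D$ be the shortest-path metric of the subdivided $H$, restricted to $V$. Then $D(a,b)\ge|a-b|$ on $V$, and $D(a,b)\le2\sqrt d\,|a-b|$ on $X$.

At each scale $L$ where a tube is bought, apply Lemma 5 to an $L$-net $N_L$ of $(X,D)$, with
$$r=\delta^4L,\qquad R=20\sqrt d\,L.$$
Assign each tube of this scale to a point $p\in N_L$ within $D$-distance $L$ of its centre. Then $X_\tau$ lies within Euclidean distance $5L$ of $p$. Call $p$ *active* if it receives a tube, and put $\mu(p)=L+\sigma(p)$.

Let $(x,y)$ be the witness of a tube assigned to $p$. By (G1), a path of length at most $r$ uses only pieces of $T$ and gadgets of smaller scales. These were present when $(x,y)$ was examined, so $D_r(x,y)>(1+\varepsilon)\|x-y\|$. By (G2),
$$D_r(x,y)-D(x,y)>\varepsilon L/8.$$
Lemma 5(c) now gives $\sigma(p)\gtrsim\varepsilon L$. Together with (5), this yields
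$$\sum_L\ \sum_{p\text{ active}}\mu(p)\lesssim\varepsilon^{-1}\log(1/\varepsilon)\,W.\tag{15}$$

By Lemma 5(a) and (12), any subset $Z\subseteq B_D(p,R)$ that is $w_j$-separated in Euclidean distance satisfies
$$|Z|\lesssim\mu(p)/w_j.\tag{16}$$

We also use the following fact, valid in any metric.

**(P)** Suppose a path has steps of length at most $s$ and endpoints at least $t$ apart. Then it passes within $s$ of at least $t/(4s)$ points of any $s$-net of a set containing it.

To see this, take the first vertex at distance at least $4si$ from the start, for each integer $0\le i\le t/(4s)$. These vertices are more than $2s$ apart, so their nearest net points are distinct.

### 4.3 Thin and wide tubes

Fix a scale where a tube is bought. For $a\in X$ and $u\in\mathcal D$, call $(a,u)$ *$j$-wide* if $C_u(a;100w_j,5\ell_j)$ contains a path of the subdivided $T$ whose endpoints $z,z'$ satisfy $|(z-z')^\perp|\ge40w_j$. Otherwise call it *$j$-thin*. A tube $(x,u,L)$ is *wide* or *thin* according as $(x,u)$ is $0$-wide or $0$-thin.

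Thin pairs are few because the tree must run in their direction.

**Lemma 6.** Let $\mathcal F$ be a multiset of $j$-thin pairs. Suppose that, for each $u$, the points paired with $u$ are $(u,j)$-sparse.

**(i)** Each $z\in V$ lies in $O((5/4)^{j(d-1)})$ of the cylinders $C_u(a;50w_j,4\ell_j)$ with $(a,u)\in\mathcal F$.

**(ii)** If all the points $a$ are within Euclidean distance $5L$ of $p\in N_L$, then $\ell_j|\mathcal F|\lesssim(5/4)^{j(d-1)}\mu(p)$.

*Proof.* For each $z\in V$, fix an *arm*: a path in $T$ from $z$, stopped at its first vertex at Euclidean distance at least $\ell_j/2$ from $z$. It exists because $X$ has Euclidean diameter at least $L$. It stays within distance $\ell_j$ of $z$.

(i) Suppose $z\in C_u(a;50w_j,4\ell_j)$ with $(a,u)\in\mathcal F$. The perpendicular displacement along the arm of $z$ stays below $40w_j$. Otherwise its initial segment, up to the first vertex where this fails, would show that $(a,u)$ is $j$-wide.

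Thus $u$ is within angle $O(w_j/\ell_j)$ of the line through the ends of the arm. This line does not depend on $u$, so by (12) there are $O((5/4)^{j(d-1)})$ possible directions. Sparsity allows $O(1)$ points $a$ for each direction.

(ii) The arms of the points $a$ lie in $B_D(p,R)$. Indeed, let $z$ be on such an arm, and let $b$ be the last point of $X$ on the arm at or before $z$. Then $|b-p|\le6L$, so $D(p,b)\le12\sqrt d\,L$. The part from $b$ to $z$ is straight, so $D(b,z)\le2\sqrt d\,L$.

Let $Z$ be a Euclidean $w_j$-net of the union of these arms. By the argument for (i), the arm of $a$ lies in $C_u(a;40w_j,\ell_j)$. By (P), the cylinder $C_u(a;50w_j,4\ell_j)$ therefore contains $\Omega(\ell_j/w_j)$ points of $Z$. Double counting with (i) and (16) gives
$$|\mathcal F|\,\ell_j/w_j\lesssim(5/4)^{j(d-1)}\mu(p)/w_j.\qquad∎$$

To pay for wide tubes, we contract their direction. Put
$$A_uz=z^\perp+\delta\langle z,u\rangle u,\qquad D^u(a,b)=|A_u(a-b)|.$$

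**Lemma 7.** Fix $u\in\mathcal D$ and a level $j$. The wide tubes $\tau=(x,u,L)$ of direction $u$, over all scales, have budgets $\sigma_j(\tau)$ such that:

**(i)** $\sum_\tau\sigma_j(\tau)\lesssim(j+1)W$;

**(ii)** $\sigma_j(\tau)\gtrsim\delta L$;

**(iii)** in $(V,D^u)$, every $\delta\ell_j$-separated subset of $B(x,200\delta L)$ has $O(\sigma_j(\tau)/(\delta\ell_j))$ points.

*Proof.* The space $(V,D^u)$ is Euclidean, and $T$ has length at most $W$ in it. The centres of the tubes of type $(u,L)$ are $\delta L$-separated in this space. Apply Lemma 5 to the centres of the wide ones, with $R=200\delta L$ and $r=c_1\delta\ell_j$, where $c_1\le1/10$ is a small absolute constant. Since $R/r=O(5^j)$, inequality (5) gives (i).

Let $(x,y)$ be the witness of a wide tube. One endpoint $z$ of the path showing wideness satisfies
$$20\delta L\le|(z-x)^\perp|\le100\delta L,\qquad|\langle z-x,u\rangle|\le5L.$$
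So $A_u(z-x)$ makes an angle between $75^\circ$ and $105^\circ$ with $u$. By (13), $A_u(y-x)$ makes an angle of at most $50^\circ$ with $u$.

These two vectors have lengths in $[\delta L/2,105\delta L]$ and enclose an angle in $[25^\circ,155^\circ]$. By compactness, all three triangle inequalities for $x,y,z$ in $D^u$ have slack at least $c_0\delta L$, for an absolute constant $c_0>0$. Take $c_1\le c_0/22$. Lemma 5(c) then gives (ii).

Finally, (iii) follows from (ii) and Lemma 5(a). ∎

### 4.4 Proof of Theorem 3

Each tube costs $O(L)$. By Lemma 7 with $j=0$, the wide tubes of one direction cost $O(W/\delta)$ in total. Summing over $\mathcal D$ gives $O(\delta^{-d}W)$.

By Lemma 6(ii) with $j=0$, the thin tubes assigned to $p$ satisfy
$$\sum_{\tau\text{ thin, assigned to }p}L\lesssim\mu(p).\tag{17}$$
By (15), all thin tubes together cost $O(\varepsilon^{-1}\log(1/\varepsilon)W)$. Since $d\ge2$, the graph $H$ has lightness $O(\varepsilon^{-d})$.

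To bound the degree, build $H$ and a greedy spanner $G$, both with parameter $\varepsilon'=\varepsilon/3$. Replace each edge of $H$ by a shortest path in $G$. The resulting subgraph of $G$ has stretch at most $(1+\varepsilon')^2\le1+\varepsilon$, and weighs at most twice as much as $H$.

The standard cone argument bounds the degree of $G$. Suppose $xa$ is added after $xb$, and the unit vectors of $a-x$ and $b-x$ in the given norm are within $\varepsilon'/2$. Then
$$\|a-b\|\le\|a-x\|-(1-\varepsilon'/2)\|b-x\|.$$
So the pair $ab$ was examined before $xa$. The route through $b$ already has length at most
$$\|b-x\|+(1+\varepsilon')\|a-b\|\le(1+\varepsilon')\|a-x\|,$$
a contradiction. The edge directions at $x$ are thus $\varepsilon'/2$-separated on the unit sphere of the norm. Comparing volumes in a shell around that sphere bounds their number by $O(\varepsilon^{-(d-1)})$. ∎

### 4.5 Proof of Theorem 4

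By (14), it suffices to charge $\ell_j$ to each triple $(\tau,j,a)$ with $a\in X_j(\tau)$ and bound the total charge. Here $\varepsilon=\Theta(\delta^2)$, so (15) reads
$$\sum_L\ \sum_{p\text{ active}}\mu(p)\lesssim\delta^{-2}\log(1/\delta)\,W.\tag{18}$$
Write $u$ for the direction of $\tau$. Every triple falls under at least one of three cases.

**Case 1: $(a,u)$ is $j$-thin.** Each set $X_j(\tau)$ is $(u,j)$-sparse, and the centres of type $(u,L)$ are $(u,0)$-sparse. So the multiset union of the sets $X_j(\tau)$ over tubes of that type is $(u,j)$-sparse.

By Lemma 6(ii), the level-$j$ charge from tubes assigned to $p$ is $O((5/4)^{j(d-1)}\mu(p))$. By (12) and (18), the total charge is
$$O\big(\delta^{-2-2(d-1)/7}\log(1/\delta)\,W\big).$$
This is $O(\delta^{-d}W)$, because $2+2(d-1)/7<d$ for $d\ge3$.

**Case 2: $\tau$ is thin.** Let $E_j(p)$ be the level-$j$ charge from the thin tubes assigned to $p$. We bound it in two ways.

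Counting lattice cells gives $|X_j(\tau)|\lesssim4^{j(d-1)}5^j$. By (17),
$$E_j(p)\lesssim4^{j(d-1)}\mu(p).$$

Next, let $Z$ be a Euclidean $w_j$-net of the points of $X$ within $5L$ of $p$. Map each relevant pair $(\tau,a)$, with $\tau=(x,u,L)$, to a point $z\in Z$ within $w_j$ of $a$. Then $z\in C_u(x;4\delta L,4L)$. By Lemma 6(i) at level $0$, each $z$ is used by $O(1)$ thin tubes. By sparsity, each tube uses it $O(1)$ times. Hence (16) and (12) give
$$E_j(p)\lesssim\ell_j|Z|\lesssim\delta^{-1}(4/5)^j\mu(p).$$

Choose $\theta=\theta(d)\in(0,1)$ so small that $4^{(d-1)\theta}(4/5)^{1-\theta}<1$. Take the geometric mean of the two bounds, with weights $\theta$ and $1-\theta$, and sum over $j$. This gives
$$\sum_jE_j(p)\lesssim\delta^{-1+\theta}\mu(p).$$
By (18), the total charge is $O(\delta^{-3+\theta}\log(1/\delta)W)$. This is $O(\delta^{-d}W)$ for $d\ge3$.

**Case 3: $\tau$ is wide and $(a,u)$ is $j$-wide.** Fix $\tau=(x,u,L)$ and $j$, and let $M$ be the number of such points $a$. Put $s=\delta\ell_j\le w_j$. In the metric $D^u$, let $Z$ be an $s$-net of $B(x,200\delta L)$.

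For each such $a$, the cylinder $C_u(a;100w_j,5\ell_j)$ contains a tree path whose endpoints are at $D^u$-distance at least $40w_j$. This path lies in $B(x,200\delta L)$. By (P), the cylinder $C_u(a;101w_j,6\ell_j)$ contains $\Omega(w_j/s)$ points of $Z$. These cylinders have bounded overlap, since $X_j(\tau)$ is sparse. Lemma 7(iii) gives
$$Mw_j/s\lesssim|Z|\lesssim\sigma_j(\tau)/s.$$
The charge is therefore
$$M\ell_j\lesssim\delta^{-1}(4/5)^j\sigma_j(\tau).$$
By Lemma 7(i), the total over all tubes and levels is at most a constant times
$$|\mathcal D|\,\delta^{-1}\sum_{j\ge0}(j+1)(4/5)^j\,W\lesssim\delta^{-d}W.$$

Each case contributes $O(\delta^{-d}W)=O(\varepsilon^{-d/2}W)$, which proves Theorem 4. ∎
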